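\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\ee{\mathbb{E}}
\def\zz{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\err}{err}

\begin{document}

\title[Characteristic Polynomials of the Anderson Model]
{On the Second-Order Correlation Function \\[5pt]
of the Characteristic Polynomial \\[5pt] of the Anderson Model}
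\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the second-order correlation function of the characteristic polynomial of the Anderson model in dimension $d\ge3$ has a phase transition in the infinite-volume limit. For strong disorder, the normalized correlation function tends to $1$ on the scale of the eigenvalue spacing. For weak but fixed disorder, at an energy inside the band, each of its limit functions has infinitely many zeros. They are all real, and their density agrees with the value predicted by the Gaussian Orthogonal Ensemble, up to an error which vanishes with the disorder. The potential need only have finite variance. The proof combines stable polynomials with estimates for effective resistances.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of \textsc{Keating} and \textsc{Snaith} \cite{KS}, the correlation functions of characteristic polynomials have served as a test of universality in random matrix theory. For Hermitian Wigner matrices they are governed by the sine kernel (\textsc{G\"otze} and \textsc{K\"osters} \cite{GK}, \textsc{T.~Shcherbina} \cite{S1}). For real symmetric matrices this role is played by
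$$
T(x):=\frac12\Big(\frac{\sin x}{x^3}-\frac{\cos x}{x^2}\Big),\qquad T(0)=\frac16 .
$$
To be precise, for an $N\times N$ random matrix $H$ and an energy $E$, put
\begin{equation}\label{defPhi}
\Phi_N(\xi):=\frac{\ee\big(\det(H-E-\xi/N)\,\det(H-E+\xi/N)\big)}{\ee\,\det(H-E)^2}\qquad(\xi\in\cc).
\end{equation}
If $H$ is a normalized real symmetric Wigner matrix and $\varrho>0$ is the semicircle density at $E$, then
\begin{equation}\label{GOE}
\lim_{N\to\infty}\Phi_N(\xi)=6\,T(2\pi\varrho\,\xi).
\end{equation}
This is due to \textsc{Br\'ezin} and \textsc{Hikami} \cite{BH} for the Gaussian Orthogonal Ensemble (GOE), and to \textsc{K\"osters} \cite{Ko} in general. The limit oscillates, and its positive zeros have density $2\varrho$.

Matrices with a spatial structure may behave differently. For one-dimensional Gaussian band matrices of width $W\gg\sqrt N$, the Wigner limits persist (\textsc{T.~Shcherbina} \cite{S2,S3}). For $W\ll\sqrt N$, in the Hermitian case, the normalized correlation function tends to $1$ (\textsc{M.~Shcherbina} and \textsc{T.~Shcherbina} \cite{SS}). Band matrices were studied in this connection as a substitute for the Anderson model, in which only the diagonal is random and the transition should occur at a disorder strength independent of $N$.

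In this paper we establish the transition for the Anderson model itself. Let $\Lambda=(\zz/L\zz)^d$, let $N=L^d$, and let $K$ be the adjacency matrix of $\Lambda$. We consider
\begin{equation}\label{model}
H=K+\lambda\diag(V_x)_{x\in\Lambda},\qquad \ee V_x=0,\quad \ee V_x^2=1,
\end{equation}
where $\lambda>0$ and the $V_x$ are independent real random variables. Let $\varrho(E)$ be the density of states of the adjacency operator of $\zz^d$. For $d\ge3$ it is continuous, and it is positive on $(-2d,2d)$. Let $C_{xy}$ denote the cofactors of $H-E$, so that $C_{xy}=\det(H-E)\,(H-E)^{-1}_{xy}$ whenever the inverse exists.

\begin{theorem}\label{main}
Let $d\ge3$, and let $\Phi_N$ be defined by \eqref{defPhi} and \eqref{model}. For fixed $\lambda$ and $E$, the functions $\Phi_N$ are locally uniformly bounded as $L\to\infty$, and each subsequential limit $\Phi$ has only real zeros.

\smallskip\noindent
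{\rm(a)} If $\lambda^2+E^2>4d^2$, then $\Phi_N\to1$.

\smallskip\noindent
{\rm(b)} Let $|E|<2d$ and $\eps>0$. There is $\lambda_0=\lambda_0(d,E,\eps)>0$ such that the following holds for every fixed $\lambda\in(0,\lambda_0)$. For each subsequential limit $\Phi$, the density
$$
D:=\lim_{X\to\infty}\frac1X\,\#\{\text{zeros of $\Phi$ in $(0,X]$, with multiplicity}\}
$$
exists, is positive, and satisfies $|D-2\varrho(E)|\le\eps$. Moreover,
\begin{equation}\label{LRO}
\liminf_{L\to\infty}\ \frac1{N^2}\sum_{x,y\in\Lambda}\frac{\ee\,C_{xy}^2}{\ee\,\det(H-E)^2}\ \ge\ \varrho(E)\,\lambda^{2d}.
\end{equation}
\end{theorem}

Part (a) is elementary, and the substance lies in part (b). Inequality \eqref{LRO} expresses long-range order: when the potential is weighted by $\det(H-E)^2$, the mean square of the Green function does not decay with the distance. The theorem does not identify $\Phi$ with $6T(\pi D\xi)$. That question, and the case $d\le2$, are left open.

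There has recently been much progress on \emph{typical} potentials. After earlier work on diffusion, for which see \textsc{Black}, \textsc{Drogin} and \textsc{Hern\'andez} \cite{BDH}, a preprint of \textsc{OpenAI} \cite{O1} obtains absolutely continuous spectrum for $d\ge3$ and fixed weak uniform disorder. \textsc{Yang} and \textsc{Yin} \cite{YY} prove GOE eigenvalue statistics for $L^{-1/2+\eps}\le\lambda\le L^{-\eps}$, and announce them for Gaussian potentials at fixed small $\lambda$. Such results do not determine $\Phi_N$. The weight $\det(H-E)^2$ changes the law of the potential at every site, so the averages in \eqref{defPhi} are in general carried by potentials whose probability is exponentially small in $N$. We know of no earlier result on $\Phi_N$ in the regime of part (b).

The proof rests on a local law for the weighted resolvent which holds down to a constant multiple of the eigenvalue spacing (Proposition~\ref{prop}). To obtain it, we trade variance of the potential for an imaginary part of the energy, site by site. This is a version of the characteristic flow of \textsc{von Soosten} and \textsc{Warzel} \cite{SW}, also used in \cite{YaY,O1,YY}. Along the flow we follow resistances in the network whose conductances are the mean squares of the resolvent entries. The inverse Laplacian of a similar network is followed in \cite{O1}; see \cite[Section~1.2]{YY}.

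Our main new ingredient is Lemma~\ref{energy}, an exact inequality for the averaged network. It comes from the theory of stable polynomials, in the tradition of \textsc{Heilmann} and \textsc{Lieb} \cite{HL} and of \textsc{Marcus}, \textsc{Spielman} and \textsc{Srivastava} \cite{MSS}. The idea of combining stability with a gradually removed pinning field was suggested by what we recall of the preprint \cite{O2} on the Heisenberg ferromagnet. No result of \cite{O1,O2,YY} is used.

\section{Stable Polynomials}

In this section $\Lambda$ is any finite set, and $A=A_0+\diag(v_x)$. Here $A_0$ is a complex symmetric matrix with $\im A_0=-\diag(\eta_x)$, $\eta_x>0$, and the $v_x$ are independent centred real variables with variances $t_x\ge0$. Then $G:=A^{-1}$ is symmetric. We write
$$
\av X:=\frac{\ee(|\det A|^2X)}{\ee|\det A|^2},\qquad \|X\|:=\av{|X|^2}^{1/2},
$$
and we form $\Var$ and the sesquilinear $\Cov$ with respect to $\av{\,\cdot\,}$. Put
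$$
S_{xy}:=\|G_{xy}\|^2,\qquad g_x:=\av{G_{xx}},\qquad \gamma_x:=\im g_x .
$$
From $\im G=G\diag(\eta_x)G^*$ we get the Ward identity
\begin{equation}\label{ward}
\sum_yS_{xy}\eta_y=\gamma_x .
\end{equation}

The product of $\det A$ with a minor of $G$ is affine in each $v_x$. For two polynomials $P,Q$ with this property, $\ee(P\bar Q)$ depends only on the variances. We may therefore assume that $v_x=\pm t_x^{1/2}$. With $\partial_x=\partial/\partial v_x$, we have $\frac{\partial}{\partial t_x}\ee|P|^2=\ee|\partial_xP|^2$, and $\ee(v_xP\bar Q)=t_x\ee(P\,\overline{\partial_xQ})$ if $\partial_xP=0$. Thus, for $F=G_{ab}-z$ with $z\in\cc$,
\begin{equation}\label{ibp}
\av{v_xG_{xy}}=t_x\av{G_{xy}\overline{G_{xx}}},\qquad
\av{v_xG_{xy}\bar F}=t_x\av{G_{xy}\,\overline{(G_{xx}F-G_{ax}G_{xb})}}.
\end{equation}

Fix $m\in\cc$ with $\gamma:=\im m>0$, and put $\delta_x:=G_{xx}-m$. Let $\cD_x$ be the derivative in the direction in which $t_x$ has velocity $1$ and $(A_0)_{xx}$ has velocity $-\bar m$. In particular, $\cD_x\eta_x=-\gamma$. Since $\cD_x\ee|P|^2=\ee|\partial_xP-mP|^2-|m|^2\ee|P|^2$, we obtain
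\begin{equation}\label{flow}
\cD_x\|F\|^2=\|\delta_xF-G_{ax}G_{xb}\|^2-\|\delta_x\|^2\|F\|^2 .
\end{equation}

Our first lemma is a special case of known facts (\textsc{Lieb} and \textsc{Sokal} \cite{LS}, \textsc{Br\"and\'en} \cite{Br}). We write $\im Y=(Y-Y^*)/2i$.

\begin{lemma}\label{stable}
Let $X$ be a square matrix with entry $v_x$ at the positions $(i_x,j_x)$ and $(j_x,i_x)$ and with zeros elsewhere, all indices $i_x,j_x$ being distinct. For a deterministic matrix $Y$ and vectors $\xi,\zeta$, write
$$
\ee\det(Y+X+u\,\xi\xi^*+w\,\zeta\zeta^*)=Z_{00}+uZ_{10}+wZ_{01}+uwZ_{11}.
$$
{\rm(a)} If $\im Y$ is positive definite, then $Z_{00}\ne0$ and $Z_{11}/Z_{00}\notin(0,\infty)$.

\noindent
{\rm(b)} If $Y$ is Hermitian, then $Z_{10}Z_{01}\ge Z_{00}Z_{11}$.
\end{lemma}

\begin{proof}
Suppose that $Z_{00}\ne0$ whenever $\im Y>0$. For such $Y$, the polynomial has no zero with $\im u,\im w>-c$, for some $c>0$. If $Z_{11}\ne0$, then Hurwitz's theorem, with $u\to i\infty$, shows the same for $Z_{10}+wZ_{11}$. Hence $-Z_{00}/Z_{10}$ and $-Z_{10}/Z_{11}$ lie in the open lower half-plane, and their product is not positive. So the first claim of (a) implies the second.

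The first claim is clear if there are no random variables. Averaging over one further variable $v_x$ replaces $Z_{00}$ by $Z_{00}-t_xZ_{11}$, where $\xi=e_{i_x}$ and $\zeta=e_{j_x}$. Thus (a) follows by induction.

In (b) the coefficients are real, and by Hurwitz's theorem the polynomial either vanishes identically or has no zero with $\im u,\im w>0$. If the inequality failed, the map $u\mapsto-(Z_{00}+uZ_{10})/(Z_{01}+uZ_{11})$ would preserve the upper half-plane and produce such a zero.
\end{proof}

\begin{lemma}\label{triangle}
Let $F=G_{ab}-z$ and $F'=G_{a'b'}-z'$. Then
\begin{align}
\big|\,\|FF'-G_{ab'}G_{a'b}\|-\|F\|\,\|F'\|\,\big|&\le(S_{ab'}S_{a'b})^{1/2},\label{tri}\\
|\Cov(G_{ab},G_{a'b'})|&\le(S_{ab'}S_{a'b})^{1/2}.\label{cov}
\end{align}
\end{lemma}

\begin{proof}
Let $\hat A=A\oplus I_2$, with new basis vectors $\hat e_1,\hat e_2$. Put
$$
\xi_1=e_a+\hat e_1,\quad \xi_2=e_{a'}+\hat e_2,\quad \zeta_1=e_b-z\hat e_1,\quad \zeta_2=e_{b'}-z'\hat e_2 .
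$$
The matrix $\Gamma=(\xi_i^*\hat A^{-1}\zeta_j)$ has rows $(F,G_{ab'})$ and $(G_{a'b},F')$. By the Schur complement formula,
\begin{multline*}
\det\begin{pmatrix}\sum u_j\zeta_j\zeta_j^*&\hat A\\ \hat A^*&\sum w_i\xi_i\xi_i^*\end{pmatrix}\\
=\pm|\det A|^2\Big(1-\sum_{i,j}w_iu_j|\Gamma_{ij}|^2+u_1u_2w_1w_2|\det\Gamma|^2\Big).
\end{multline*}
Apply Lemma~\ref{stable}\,(b) in the variables $u_1,w_1$, with $u_2=1$ and $w_2=s\in\rr$. Writing $n_{ij}=\|\Gamma_{ij}\|^2$ and $n_*=\|\det\Gamma\|^2$, we get
$$
n_{11}+s\,(n_{12}n_{21}-n_{11}n_{22}-n_*)+s^2n_{22}n_*\ge0\qquad(s\in\rr).
$$
The discriminant is nonpositive, which gives \eqref{tri}.

Now take $z=\av{G_{ab}}-re^{i\phi}$ and $z'=\av{G_{a'b'}}-re^{i\phi'}$. As $r\to\infty$,
$$
\frac{n_*-n_{11}n_{22}}{2r^2}\to\re\big(e^{i(\phi'-\phi)}\Cov(G_{ab},G_{a'b'})\big)+\re\big(e^{-i(\phi+\phi')}z_0\big),
$$
where $z_0$ does not depend on $\phi,\phi'$. By \eqref{tri}, the limit is at most $(n_{12}n_{21})^{1/2}$. The two phases on the right can be chosen independently, so \eqref{cov} follows.
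\end{proof}

Combining \eqref{flow} with \eqref{tri}, we find that
\begin{equation}\label{derbound}
\big|\cD_x\|F\|^2\big|\le S_{ax}S_{xb}+2\|\delta_x\|\|F\|(S_{ax}S_{xb})^{1/2},\qquad
|\cD_xg_a|\le\|\delta_x\|\,S_{ax}.
\end{equation}
The second bound follows from the first by taking $b=a$ and $z\to\infty$.

A \emph{system of leads} is a finite set of indices $i$, each with a site $x(i)$ and a weight $\eta_i>0$, such that the weights at each site $x$ add up to $\eta_x$. We write $S_{ij}$ for $S_{x(i)x(j)}$, and likewise $S_{xi}$ and $\gamma_i$. For a real function $\varphi$ on the leads, put
$$
\bar\varphi_x:=\frac1{\gamma_x}\sum_iS_{xi}\eta_i\varphi_i,\qquad
\cE_x(\varphi):=\sum_iS_{xi}\eta_i(\varphi_i-\bar\varphi_x)^2 .
$$

\begin{lemma}\label{energy}
For every system of leads, every $\varphi$ and every site $x$,
\begin{equation}\label{energyineq}
\frac12\sum_{i,j}\eta_i\eta_j\,(\cD_xS_{ij})\,(\varphi_i-\varphi_j)^2\ \ge\ (\gamma-2\|\delta_x\|)\,\cE_x(\varphi).
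\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\bar\varphi_x=0$. Let
$$
Y(\tau)=\begin{pmatrix}U(\tau)&\re A\\ \re A&W(\tau)\end{pmatrix},
$$
where $U$ and $W$ are diagonal, with
$$
U_{yy}=\sum_{x(i)=y}\eta_i(\tau+\varphi_i),\qquad W_{yy}=-\sum_{x(i)=y}\frac{\eta_i}{\tau+\varphi_i}.
$$
Then $\im Y(\tau)>0$ for $\im\tau>0$. Regard $Y$ as an array of $2\times2$ blocks indexed by $\Lambda\times\Lambda$. If a $2\times2$ matrix $X$ is added to the block $(x,x)$, then
\begin{equation}\label{block}
\ee\det(Y(\tau)+X)=p(\tau)\big(1+\tr(\cG(\tau)X)+\Xi(\tau)\det X\big).
\end{equation}
This defines real rational functions $p$, $\Xi$ and a symmetric matrix $\cG$ of such functions. We put $\Delta:=\det\cG-\Xi$.

By Lemma~\ref{stable}\,(a), all poles of $\cG$ and $\Xi$ are real; call them $\sigma_j$. Also $1+u\,\xi^*\cG\xi\ne0$ for $\im u,\im\tau>0$, so that $\im\cG\le0$ in the upper half-plane. Hence
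$$
\cG(\tau)=(\text{an affine function})+\sum_j\frac{R_j}{\tau-\sigma_j}
$$
with positive semidefinite matrices $R_j$. Denote their diagonal entries by $a_j,b_j$. The function $\Xi$ omits $(0,\infty)$ in the upper half-plane. Following its argument along a small semicircle around $\sigma_j$, we see that $(\tau-\sigma_j)^2\Xi(\tau)$ has a finite nonnegative limit at $\sigma_j$. Therefore $\lim_{\tau\to\sigma_j}(\tau-\sigma_j)^2\Delta(\tau)\le a_jb_j$. Finally, Lemma~\ref{stable}\,(b), applied to orthonormal eigenvectors of $\cG(\tau)$, shows that $\Delta\ge0$ on the real line.

We next expand at $\tau=\infty$. Replace $U$ by $U/\tau$ and $W$ by $\tau W$. This leaves $p$, $\Xi$ and $\Delta$ unchanged, and multiplies the diagonal entries of $\cG$ by $\tau$ and $1/\tau$. Call the result $\tilde\cG$. With $\varphi^{(k)}=\diag(\sum_{x(i)=y}\eta_i\varphi_i^k)_{y\in\Lambda}$, the rescaled matrix is
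$$
Y_0+\frac1\tau\begin{pmatrix}\varphi^{(1)}&0\\0&\varphi^{(1)}\end{pmatrix}
-\frac1{\tau^2}\begin{pmatrix}0&0\\0&\varphi^{(2)}\end{pmatrix}+O(\tau^{-3}),
$$
where $Y_0^{-1}$ has the blocks
$$
B_{yz}=\begin{pmatrix}\im G_{yz}&\re G_{yz}\\ \re G_{yz}&-\im G_{yz}\end{pmatrix}.
$$
We have $B_{yz}B_{zy}=|G_{yz}|^2I_2$, and a product of an odd number of blocks has trace zero. Expanding the determinant and the inverse, we obtain
\begin{gather}
\frac{p(\tau)}{p(\infty)}=1+\frac1{\tau^2}\Big(\sum_i\eta_i\gamma_i\varphi_i^2-\sum_{i,j}\eta_i\eta_jS_{ij}\varphi_i\varphi_j\Big)+O(\tau^{-3}),\label{pexp}\\
\tilde\cG(\tau)=\av{B_{xx}}+\tau^{-2}\cG_2+O(\tau^{-3}),\qquad \tr\cG_2=\cE_x(\varphi).\notag
\end{gather}
The term of order $1/\tau$ in $\tilde\cG$ is absent because $\bar\varphi_x=0$. Comparison with the partial fractions gives $\cG_2=\sum_j\diag(\sigma_j,1)R_j\diag(\sigma_j,1)$. Thus
\begin{equation}\label{G2}
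\cG_2\ge0,\qquad \sum_j(a_j\sigma_j^2+b_j)=\cE_x(\varphi).
\end{equation}
Moreover, $\Delta(\infty)=S_{xx}-|g_x|^2\le\|\delta_x\|^2$.

The polynomial $\Delta(\tau)\prod_j(\tau-\sigma_j)^2$ is nonnegative on $\rr$, so it is the squared modulus of a complex polynomial there. Hence, for real $\tau$,
$$
\Delta(\tau)=\Big|z_\infty+\sum_j\frac{z_j}{\tau-\sigma_j}\Big|^2,\qquad |z_\infty|\le\|\delta_x\|,\quad |z_j|^2\le a_jb_j .
$$
By \eqref{G2}, the coefficient of $\tau^{-2}$ in $\Delta$ is
\begin{equation}\label{Delta2}
\Big|\sum_jz_j\Big|^2+2\re\Big(\bar z_\infty\sum_jz_j\sigma_j\Big)\ \ge\ -\|\delta_x\|\,\cE_x(\varphi).
\end{equation}

Now let $\cD_x$ act on the rescaled matrix through $t_x$ and $Y_0$, the terms of higher order in $1/\tau$ being kept fixed. The deterministic part of the block $(x,x)$ then has velocity $-\cM$, where $\cM=\left(\begin{smallmatrix}\gamma&\re m\\ \re m&-\gamma\end{smallmatrix}\right)$. By \eqref{block},
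$$
\frac{\cD_xp}{p}=-\tr(\tilde\cG\cM)-\Xi=\Delta-\det(\tilde\cG-\cM)-|m|^2 .
$$
We compare the coefficients of $\tau^{-2}$. By \eqref{ward}, $\cD_x\gamma_i=\sum_j\eta_j\cD_xS_{ij}-\gamma S_{xi}$. So, by \eqref{pexp}, the coefficient on the left is the left-hand side of \eqref{energyineq} minus $\gamma\cE_x(\varphi)$. The coefficient on the right is the sum of \eqref{Delta2} and
$$
\tr\big((\av{B_{xx}}-\cM)\,\cG_2\big)\ge-|g_x-m|\tr\cG_2\ge-\|\delta_x\|\,\cE_x(\varphi).
$$
This proves the lemma.
\end{proof}

\section{The Proof of Theorem \ref{main}}

Except in the proof of the theorem itself, we fix $d\ge3$ and $|E|<2d$. Positive constants $C,c$ depend only on $d$ and $E$, and $|x|$ is the maximum norm on $\zz^d$ or on $\Lambda$.

Let $M_x(z)=(K-z)^{-1}_{0x}$, $\im z>0$, be the free resolvent on $\zz^d$. There, $|(e^{itK})_{0x}|=\prod_j|J_{x_j}(2t)|$. The Bessel function $J_k$ is the Fourier transform of a function bounded by $(1-s^2)^{-1/2}1_{|s|<1}$, so its $L^{5/2}$ norm is bounded by the Hausdorff--Young inequality. Also $|J_k|\le\min(1,|k|^{-1/3})$ (\textsc{Landau} \cite{La}). Hence its $L^3$ norm is at most $C(1+|k|)^{-1/18}$, and H\"older's inequality gives
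\begin{equation}\label{disp}
\int_\rr|(e^{itK})_{0x}|\,dt\le C(1+|x|)^{-1/18}.
\end{equation}
Consequently $M_x(z)\to M_x:=M_x(E+i0)$ as $z\to E$, uniformly in $x$, and for polynomials $w$,
\begin{equation}\label{kernel}
|w(K)_{0x}|\le C(1+|x|)^{-1/18}\int_{-2d}^{2d}|w(s)|\,ds .
\end{equation}
From now on $m:=M_0$, so that $\gamma=\pi\varrho(E)$. For $a,b\in\Lambda$, we evaluate $M_{a-b}$ at a shortest representative of $a-b$.

The theorem will follow from an estimate for the weighted resolvent.

\begin{proposition}\label{prop}
For every $\eps>0$ there is $\lambda_0>0$ with the following property. If $\lambda<\lambda_0$, $L\ge\lambda^{-10}$ and $\lambda^{-2d}/N\le\eta\le\lambda^2$, then for $A=H-E-i\eta$ we have
$$
\max_{a,b\in\Lambda}\|G_{ab}-M_{a-b}\|\le\eps .
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma~\ref{stable}\,(a) to $\left(\begin{smallmatrix}s&H-E\\H-E&s\end{smallmatrix}\right)$. It shows that the even real polynomial $\Phi_N$ has only real zeros. Comparing the coefficients of $\xi^2$, we get
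\begin{equation}\label{zeros}
\Phi_N(\xi)=\prod_{j=1}^N\Big(1-\frac{\xi^2}{\xi_j^2}\Big),\qquad
\sum_j\frac1{\xi_j^2}=\frac1{N^2}\sum_{x,y}s_{xy}^2,
\end{equation}
where $s_{xy}:=(\ee\,C_{xy}^2/\ee\det(H-E)^2)^{1/2}$.

The function $f(\eta,\lambda^2):=\ee|\det(H-E-i\eta)|^2$ is a polynomial of degree $N$ in $\lambda^2$ with nonnegative coefficients. It depends on the variables $\lambda V_x-i\eta$ only through their means and second absolute moments. Hence
$$
f(\eta,\lambda^2-\eta^2)=\sum_{\sigma\in\{\pm1\}^\Lambda}|\det(K-E-i\lambda\diag\sigma)|^2\prod_x\frac{1+\sigma_x\eta/\lambda}2 .
$$
For $\eta=\kappa/N$ with $\kappa\in\rr$ fixed, the left-hand side is asymptotic to $f(\eta,\lambda^2)$. So $\Phi_N(i\kappa)$ is asymptotic to the mean of $\exp(\kappa\sum_x\sigma_x/\lambda N)$ under a probability measure on $\{\pm1\}^\Lambda$ which does not depend on $\kappa$. Since $|\Phi_N(\xi)|\le\Phi_N(i|\xi|)$, the $\Phi_N$ are locally uniformly bounded. Each limit $\Phi$ is even and of exponential type, $\log\Phi(i\kappa)$ is convex in $\kappa$, and the zeros of $\Phi$ are real by Hurwitz's theorem.

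For (a), note that $C_{xy}$ does not depend on $V_x$, and that
$$
(\lambda V_x-E)C_{xy}=1_{x=y}\det(H-E)-\sum_{x'}K_{xx'}C_{x'y}.
$$
Thus $(\lambda^2+E^2)^{1/2}s_{xy}\le1_{x=y}+\sum_{x'}K_{xx'}s_{x'y}$, a mean square analogue of the inequality of \textsc{Aizenman} and \textsc{Molchanov} \cite{AM}. Taking $\ell^2$ norms in $x$, we see that $\sum_xs_{xy}^2$ is bounded. By \eqref{zeros}, $\Phi_N\to1$.

For (b), we may assume that $\eps\le\varrho(E)$. With $\eta=\kappa/N$, translation invariance gives
\begin{equation}\label{logder}
\frac{d}{d\kappa}\log\Phi_N(i\kappa)=\sum_j\frac{2\kappa}{\kappa^2+\xi_j^2}=2\im\av{G_{00}}.
\end{equation}
By Proposition~\ref{prop}, this is within $2\eps$ of $2\pi\varrho(E)$ for $\lambda^{-2d}\le\kappa\le\lambda^2N$. Taking $\kappa=\lambda^{-2d}$ and using \eqref{zeros}, we obtain \eqref{LRO}. By convexity, $\pi D:=\lim_{\kappa\to\infty}\kappa^{-1}\log\Phi(i\kappa)$ exists, and \eqref{logder} gives $|D-2\varrho(E)|\le\eps$.

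By Hadamard's theorem, $\Phi(i\kappa)=\prod(1+\kappa^2/\xi^2)$, the product being over the positive zeros $\xi$ of $\Phi$. The Tauberian theorem of \textsc{Valiron} and \textsc{Titchmarsh} \cite{Ti} states that if the logarithm of such a product is asymptotic to $\pi D\kappa$, then the number of $\xi\le X$ is asymptotic to $DX$. This completes the proof.
\end{proof}

We turn to Proposition~\ref{prop}. We may take $\eps$ small in terms of $d$ and $E$, and then $\lambda$ small in terms of $\eps$. The symbol $o(1)$ refers to $\lambda\to0$, uniformly in everything except $d,E,\eps$. Put
$$
\ell:=\lambda^{-2},\qquad R:=\lambda^{-2-\eps},\qquad \alpha:=\frac1{150d}.
$$

Let $\Sigma$ be diagonal with $|\Sigma_x|\le C\lambda^2$ and $\im\Sigma_x\le-c\lambda^2$. Conjugation by an exponential weight (\textsc{Combes} and \textsc{Thomas} \cite{CT}) gives, on $\Lambda$ or on $\zz^d$,
\begin{equation}\label{CT}
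|(K-E+\Sigma)^{-1}_{xy}|\le C\ell\,e^{-c|x-y|/\ell}.
\end{equation}
If $\Sigma$ is constant, the resolvent on $\Lambda$ is the periodization of that on $\zz^d$. Since $L\ge\ell^5$, it follows that
\begin{equation}\label{const}
(K-E+\Sigma)^{-1}_{xy}=M_{x-y}+o(1)\qquad(\Sigma\text{ constant}).
\end{equation}

A \emph{profile} is a function $\theta:\Lambda\to[0,1]$ such that $\theta_x\le e^{|x-y|/R}\theta_y$ for all $x,y$. The set of profiles is convex and translation invariant. If $\theta$ and $\theta'$ are profiles, so are $\max(\theta,\theta')$ and $\theta+\theta'-\theta\theta'$. To a profile we associate the ensemble of Section~2 with
$$
A_0=K-E-i\eta+\lambda^2\bar m\diag(\theta_x),\qquad t_x=\lambda^2(1-\theta_x).
$$
Thus $\eta_x=\eta+\lambda^2\gamma\theta_x$. The profile $0$ gives the ensemble of Proposition~\ref{prop}, and the profile $1$ gives a deterministic matrix. Let $\err(\theta):=\max_{a,b}\|G_{ab}-M_{a-b}\|$. We shall argue by continuity in $h\in[0,1]$, under the hypothesis
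\begin{equation}\label{hyp}
\err(\theta)\le\eps\quad\text{for all profiles }\theta\ge h .
\end{equation}
For these profiles, $S_{xy}\le C$, $\|\delta_x\|\le\eps$ and $\gamma/2\le\gamma_x\le2\gamma$.

Along a path of profiles $\theta\ge h$, the derivative is $-\lambda^2\sum_x\dot\theta_x\cD_x$. Suppose that $\lambda^2|\dot\theta_x|\le C\omega_x$, where $0\le\omega_x\le\eta_x$. Then \eqref{derbound}, \eqref{ward} and the Cauchy--Schwarz inequality give, for $|z|\le C$,
\begin{equation}\label{path}
\Big|\frac d{ds}\|G_{ab}-z\|^2\Big|\le C\Big(\sum_xS_{bx}\omega_x\Big)^{1/2}.
\end{equation}
For $|u|\le R$, apply this to the segment from $\theta$ to $\theta(\cdot+u)$, with $\omega_x=\eta_x|u|/R$. We obtain
\begin{equation}\label{slow}
\big|\,\|G_{a+u,b+u}-z\|^2-\|G_{ab}-z\|^2\big|\le C(|u|/R)^{1/2}.
\end{equation}
Taking $z=0,1,i$, we see that $\av{G_{ab}}$ and $\Var G_{ab}$ vary equally slowly.

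The next two lemmas are proved in Sections~4 and~5. The first deals with sites at which the profile is not too small.

\begin{lemma}\label{local}
Assume \eqref{hyp}. If $\theta\ge h$ is a profile and $\theta_b\ge\lambda^\alpha$, then $\|G_{ab}-M_{a-b}\|=o(1)$ for all $a$.
\end{lemma}

The second will allow us to raise the profile near a site $b$. For $\beta>0$, put
\begin{gather*}
\chi_x:=e^{-|x-b|/R}+R^{-d}\Big(1+\frac{|x-b|}{(d+1)R}\Big)^{-d-1}+\frac1N,\\
\theta^\beta:=\theta+(1-\theta)\min(1,\beta\chi),\qquad \omega^\beta:=\lambda^2\gamma\,(\theta^\beta-\theta).
\end{gather*}
Then $\theta^\beta\ge\theta$ is a profile, and $\omega^\beta_x$ is the resulting increase of $\eta_x$.

\begin{lemma}\label{escape}
Assume \eqref{hyp}. If $\theta\ge h$ is a profile, $\theta_b<\lambda^\alpha$ and $0<\beta\le\frac13$, then in the ensemble of $\theta^\beta$,
$$
\ell^{-d}\sum_{|y-b|\le\ell}\ \sum_xS_{yx}\,\omega^\beta_x\le C\lambda^{-C\eps}\beta^{1/2}.
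$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop}]
We claim that \eqref{hyp} implies $\err(\theta)=o(1)$ for all profiles $\theta\ge h$. Fix $a$ and $b$. By Lemma~\ref{local}, we may assume that $\theta_b<\lambda^\alpha$. Let $J(\beta)$ be the mean of $\|G_{a+u,b+u}-M_{a-b}\|^2$ over $|u|\le\ell$, in the ensemble of $\theta^\beta$. Since $\chi_b\ge1$ and $\ell/R=o(1)$, Lemma~\ref{local} and \eqref{slow} give $J(\lambda^\alpha)=o(1)$. By \eqref{path} with $s=\log\beta$, and by Lemma~\ref{escape},
$$
|J(0)-J(\lambda^\alpha)|\le C\lambda^{-C\eps}\int_0^{\lambda^\alpha}\beta^{1/4}\,\frac{d\beta}\beta\le C\lambda^{\alpha/4-C\eps}=o(1).
$$
Another application of \eqref{slow} proves the claim.

For fixed $\lambda,L,\eta$, the maximum of $\err(\theta)$ over the profiles $\theta\ge h$ is continuous in $h\in[0,1]$. By \eqref{const}, it is at most $\eps/2$ at $h=1$. By the claim, it never lies in $(\eps/2,\eps]$. Hence it is at most $\eps/2$ at $h=0$.
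\end{proof}

\section{The Proof of Lemma \ref{local}}

We have $\theta_y\ge c\lambda^\alpha$ for $|y-b|\le2R$. Thus \eqref{ward} gives
\begin{equation}\label{rows}
\sum_{|y-b|\le2R}S_{xy}\le C\lambda^{-2-\alpha}\qquad(x\in\Lambda).
\end{equation}

\emph{The variance.} We first show that
\begin{equation}\label{var}
\Var G_{ab'}\le C\lambda^{2\alpha}\qquad(a\in\Lambda,\ |b'-b|\le R).
\end{equation}
Let $n=\lfloor\lambda^{-2+5\alpha}\rfloor$ and $E=2d\cos\phi_0$. Define polynomials $w$ and $q$ by
$$
w(2d\cos\phi)=\frac{\sum_{j=1}^n\cos j\phi\,\cos j\phi_0}{\sum_{j=1}^n\cos^2j\phi_0},\qquad q(s)=\frac{1-w(s)}{s-E}.
$$
The usual bounds for the Dirichlet kernel give $|w(s)|+|q(s)|/n\le C/(1+n|s-E|)$ on $[-2d,2d]$. The real symmetric matrices $W=w(K)$ and $Q=q(K)$ have range at most $n$, and $W$ has bounded operator norm. By \eqref{kernel},
\begin{equation}\label{WQ}
\sum_xQ_{0x}^2\le Cn,\qquad |(W^2)_{0x}|\le Cn^{-1}(1+|x|)^{-1/18}.
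\end{equation}
Write $A=K-E+B$, where $B$ is diagonal with $B_x=v_x+O(\lambda^2)$. From $I=W+Q(A-B)$ we get $G=WG+Q-QBG$. Inserting the transpose of this identity into itself yields
$$
G=WGW-WGBQ-QBG+(WQ+Q).
$$
For $|u|\le n$, let $F_u=G_{a+u,b'+u}-\av{G_{a+u,b'+u}}$. Multiply the entry $(a+u,b'+u)$ of the last identity by $\bar F_u$, average, and sum over $u$. The deterministic term drops out, and we obtain
$$
\sum_u\|F_u\|^2=I_1-I_2-I_3,
$$
with one term for each of $WGW$, $WGBQ$ and $QBG$. These terms involve only the submatrix $G'$ with rows $|x-a|\le2n$ and columns $|y-b'|\le2n$. By \eqref{rows}, its Hilbert--Schmidt norm satisfies $\av{|G'|_{\rm HS}^2}\le Cn^d\lambda^{-2-\alpha}$.

Let $X$ be a deterministic linear combination of entries from row or column $x$ of $G$. By \eqref{ibp} and \eqref{tri}, $|\av{B_xX\bar F_u}|\le C\lambda^2\|X\|$. We use this with $X=(WG)_{a+u,x}$ for $I_2$ and with $X=G_{x,b'+u}$ for $I_3$. The Cauchy--Schwarz inequality in $(u,x)$ and \eqref{WQ} give
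$$
|I_2|+|I_3|\le C\lambda^2\,(n^{d+1})^{1/2}\av{|G'|_{\rm HS}^2}^{1/2}\le Cn^d\lambda^{2\alpha}.
$$
For $I_1$, the Cauchy--Schwarz inequality, \eqref{cov} and \eqref{WQ} give
\begin{align*}
|I_1|^2&\le\av{|G'|_{\rm HS}^2}\sum_{u,u'}\av{\bar F_uF_{u'}}\,\big((W^2)_{uu'}\big)^2\\
&\le Cn^{d-2}\lambda^{-2-\alpha}\sum_{u,u'}\frac{S_{a+u,b'+u'}}{(1+|u-u'|)^{1/9}} .
\end{align*}
For fixed $u$, the terms with $|u-u'|\le\lambda^{-1/d}$ add up to at most $C\lambda^{-1}$. By \eqref{rows}, the others add up to at most $C\lambda^{-2-\alpha+1/(9d)}$. Hence
$$
|I_1|\le Cn^d\lambda^{1/(18d)-6\alpha}\le Cn^d\lambda^{2\alpha}.
$$
So the mean of $\|F_u\|^2$ over $u$ is at most $C\lambda^{2\alpha}$. Since $(n/R)^{1/2}\le\lambda^{2\alpha}$, \eqref{var} follows from \eqref{slow}.

\smallskip
\emph{The mean.} Put $\Sigma_x=-i\eta+\lambda^2\bar m\theta_x+t_x\bar g_x$ and $\Gamma=(K-E+\Sigma)^{-1}$. Then \eqref{CT} applies to $\Gamma$. Averaging $AG=I$ and using \eqref{ibp}, we obtain
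\begin{equation}\label{dyson}
\av{G_{ba}}=\Gamma_{ba}-\sum_x\Gamma_{bx}\,t_x\Cov(G_{xa},G_{xx}).
\end{equation}
Let $\Gamma^y$ be the resolvent with $\Sigma$ replaced by the constant $\Sigma_y$. The Ward identity and \eqref{const} give
$$
\sum_x|\Gamma_{xa}|^2\le C\ell\,|\Gamma_{aa}|,\qquad \sum_x|\Gamma^y_{yx}|^2\le C\ell .
$$
By \eqref{slow}, $\Sigma_x-\Sigma_y=o(\lambda^2)$ for $|x-y|\le\ell\lambda^{-\eps/2}$. Together with \eqref{CT}, this shows that $\sum_x|\Gamma^y_{yx}|^2|\Sigma_x-\Sigma_y|^2=o(\lambda^2)$. The resolvent identity and \eqref{const} now give
$$
|\Gamma_{ya}-M_{y-a}|\le o(1)\,(1+|\Gamma_{aa}|^{1/2})\qquad(y,a\in\Lambda).
$$
The case $y=a$ shows that $|\Gamma_{aa}|\le C$ for all $a$. Hence $\Gamma_{ba}=M_{a-b}+o(1)$.

In the sum in \eqref{dyson}, the sites with $|x-b|>R$ contribute $o(1)$, by \eqref{CT}. By \eqref{var} and \eqref{rows}, the others contribute at most
$$
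C\lambda^{2+\alpha}\Big(\sum_x|\Gamma_{bx}|^2\Big)^{1/2}\Big(\sum_{|x-b|\le R}S_{xa}\Big)^{1/2}\le C\lambda^{\alpha/2}.
$$
Thus $\av{G_{ab}}=M_{a-b}+o(1)$. In view of \eqref{var}, this proves Lemma~\ref{local}. \qed

\section{The Proof of Lemma \ref{escape}}

For a system of leads, define the Dirichlet form
$$
\cE(\varphi):=\frac12\sum_{i,j}\eta_i\eta_jS_{ij}(\varphi_i-\varphi_j)^2 .
$$
The network is connected, since otherwise $G$, and hence $A$, would be block diagonal. Writing $\bar\varphi_i=\bar\varphi_{x(i)}$, we have $\sum_j\eta_jS_{ij}(\varphi_i-\varphi_j)^2=\cE_{x(i)}(\varphi)+\gamma_i(\varphi_i-\bar\varphi_i)^2$. Therefore
\begin{equation}\label{split}
2\cE(\varphi)=\sum_x\eta_x\cE_x(\varphi)+\sum_i\eta_i\gamma_i(\varphi_i-\bar\varphi_i)^2,\qquad
\frac{\partial\cE}{\partial\varphi_i}=2\eta_i\gamma_i(\varphi_i-\bar\varphi_i).
\end{equation}
Let $\beta$ decrease like $e^{-s}$, and let the weight of the lead $i$ decrease at speed $r_i\ge0$. With $r_x=\sum_{x(i)=x}r_i$, the ensemble moves in the direction $\gamma^{-1}\sum_xr_x\cD_x$. For fixed $\varphi$, Lemma~\ref{energy} yields
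\begin{equation}\label{dE}
-\frac d{ds}\cE(\varphi)\le\sum_ir_i\gamma_i(\varphi_i-\bar\varphi_i)^2+C\eps\sum_xr_x\cE_x(\varphi).
\end{equation}

\emph{Step 1: Resistances grow slowly.} Take one lead at each site, so that $0\le r_x\le\eta_x$. For $\nu:\Lambda\to\rr$ with sum zero, let
$$
\cR_\beta(\nu):=\sup_\varphi\Big(2\sum_x\nu_x\varphi_x-\cE(\varphi)\Big)
$$
be the effective resistance in the ensemble of $\theta^\beta$. It is a nonnegative quadratic form in $\nu$. A maximizer satisfies $\eta_x\gamma_x(\varphi_x-\bar\varphi_x)=\nu_x$ and $\cE(\varphi)=\cR_\beta(\nu)$. So \eqref{split} and \eqref{dE} give
$$
\frac d{ds}\cR_\beta(\nu)\le C\,\frac d{ds}\sum_x\frac{\nu_x^2}{\eta_x}+C\eps\,\cR_\beta(\nu).
$$
Let $\eta_x^\beta$ be the weights belonging to $\theta^\beta$. By Gronwall's inequality,
\begin{equation}\label{gron}
\cR_\beta(\nu)\le\Big(\frac{\beta'}{\beta}\Big)^{C\eps}\Big(\cR_{\beta'}(\nu)+C\sum_x\frac{\nu_x^2}{\eta_x^\beta}\Big)\qquad(\beta\le\beta').
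\end{equation}

\emph{Step 2: A random walk.} Let $z_*=E+i\eta-\lambda^2\bar m$. Then $\sum_x|M_x(z_*)|^2\le C\ell$. For $x\ne0$, put $\Pi_x=c\lambda^2|M_x(z_*)|^2$ if $|M_x(z_*)|\ge\ell^{-2d}$, and $\Pi_x=0$ otherwise. Put $\Pi_0=1-\sum_{x\ne0}\Pi_x$, with $c$ so small that $\Pi_0\ge\frac12$. By \eqref{CT}, $\Pi$ is supported in $|x|\le\ell^2$, and the discarded values $|M_x(z_*)|^2$ add up to $o(1)$. We also write $\Pi$ for the corresponding convolution operator on $\Lambda$.

Suppose that $\theta^\beta=1$ within distance $\ell^3$ of $y$. Let $\psi$ be the restriction of $M_{\cdot-y}(z_*)$ to this ball. By \eqref{CT}, $A\psi-e_y$ is deterministic and has $\ell^1$ norm at most $e^{-\ell}$. Multiplying by $G$ and using $S\le C$, we get $\|G_{xy}-\psi_x\|\le Ce^{-\ell}$. Hence, for such $y$,
\begin{equation}\label{cond}
\eta_x^\beta\eta_y^\beta S_{xy}\ge c\lambda^2\,\Pi_{x-y}\qquad(x\ne y).
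\end{equation}

We next bound the Fourier transform $\hat\Pi$, which takes values in $[0,1]$. By Plancherel's theorem, $\sum_{x:\,x_1=j}|M_x(z_*)|^2$ is the mean over $p_2,\dots,p_d$ of $|\zeta|^{2|j|}/|\zeta-\zeta^{-1}|^2$, where
$$
\zeta+\zeta^{-1}=z_*-2\sum_{i\ge2}\cos p_i,\qquad|\zeta|<1 .
$$
Since $|E|<2d$, we have $|\zeta|\ge1-C/\ell$ on a set of measure at least $c$. Thus $\sum_{x:\,x_1=j}\Pi_x\ge c/\ell$ for $|j|\le\ell$. By symmetry, $\hat\Pi(p)=\sum_x\Pi_x\prod_i\cos(p_ix_i)$, and so
$$
1-\hat\Pi(p)\ge\max_i\frac c\ell\sum_{|j|\le\ell}\sin^2(jp_i)\ge c\min\big(1,\ell^2\dist(p,\pi\zz^d)^2\big).
$$
Also $2dM_{e_1}=1+Em\ne0$, so that $1-\hat\Pi\ge c/\ell$ on $\pi\zz^d\setminus2\pi\zz^d$.

Now let $\Omega=\{x:|x-b|\le R^2\}$ and
$$
\mu:=\frac{\omega^{1/3}\,1_\Omega}{\lambda^2R^d},\qquad \bar\mu:=\frac1N\sum_x\mu_x,
$$
where $\omega^{1/3}$ means $\omega^\beta$ at $\beta=\frac13$. Then $0\le\mu\le CR^{-d}$ and $\sum_x\mu_x\le C$. We claim that
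\begin{equation}\label{heat}
\sum_x\big((\Pi^k\mu)_x-\bar\mu\big)^2=\frac1N\sum_{p\ne0}|\hat\mu(p)|^2\,\hat\Pi(p)^{2k}\le C\ell^{-d}(1+k)^{-d/2}.
\end{equation}
This is clear for $k=0$. For $k\ge1$, the frequencies at distance at least $1/\ell$ from $\pi\zz^d$ contribute at most $e^{-ck}\sum_x\mu_x^2$. Those at a smaller positive distance contribute at most
$$
\frac CN\sum_{j\in\zz^d\setminus\{0\}}e^{-ck\ell^2|j|^2/L^2}\le C(k\ell^2)^{-d/2}.
$$
Those in $\pi\zz^d$ contribute at most $CN^{-1}e^{-ck/\ell}$. Since $N\ge\ell^{5d}$, \eqref{heat} follows.

\smallskip
\emph{Step 3: A chain of scales.} Put $k_0=0$, $\beta_0=\frac13$, $k_1=\lceil\ell^4\rceil$, and
$$
k_{j+1}=k_j^2,\qquad \beta_j=k_j^{2d+2}\qquad(j\ge1).
$$
For $j\ge1$, the second term of $\chi$ ensures that $\theta^{\beta_j}=1$ within distance $k_j^2$ of $b$. This region contains the $\ell^3$-neighbourhood of the support of $\Pi^k\mu$ for all $k\le k_j$.

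Let $\nu_j=\Pi^{k_j}\mu-\bar\mu$. Then $\nu_j-\nu_{j+1}=(1-\Pi)\psi$, where $\psi=\sum_{k_j\le k<k_{j+1}}\Pi^k\mu$. With $(\cdot,\cdot)$ the scalar product on $\rr^\Lambda$,
$$
((1-\Pi)\psi,\varphi)=\frac12\sum_{x,y}\Pi_{x-y}(\psi_x-\psi_y)(\varphi_x-\varphi_y).
$$
For $\beta=\beta_{j+1}$, \eqref{cond} applies to every nonzero term of this sum. The Cauchy--Schwarz inequality and \eqref{heat} therefore give
\begin{align}
\cR_{\beta_{j+1}}(\nu_j-\nu_{j+1})&\le C\ell\,(\psi,(1-\Pi)\psi)\notag\\
&\le C\ell\sum_{k\ge k_j}\frac1N\sum_{p\ne0}|\hat\mu(p)|^2\,\hat\Pi(p)^{2k}\le C\ell^{1-d}(1+k_j)^{-1/2}.\label{link}
\end{align}
The last step uses $d\ge3$. We also have
\begin{equation}\label{contact}
\sum_x\frac{\nu_j(x)^2}{\eta_x^{\beta_j}}\le C\ell^{1-d}(1+k_j)^{-1/2}.
\end{equation}
Indeed, let $j\ge1$. The sites with $\theta^{\beta_j}_x=1$ are covered by \eqref{heat}. At the other sites, $\nu_j=-\bar\mu$ and $\theta^{\beta_j}\ge\beta_j/N$, so they contribute at most $C\ell/\beta_j$. For $j=0$, \eqref{contact} follows from
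\begin{equation}\label{contact0}
\sum_{x:\,\mu_x>0}\frac{\mu_x^2}{\omega_x^{1/3}}+\frac{N\bar\mu^2}{\eta}\le\frac C{\lambda^2R^d}+\frac C{N\eta}\le C\ell^{1-d}.
\end{equation}

Put $X_j=\ell^{d-1}\cR_{\beta_j}(\nu_j)$. By \eqref{gron}, \eqref{link} and \eqref{contact},
$$
X_j\le Ck_{j+1}^{C\eps}\big(X_{j+1}+(1+k_j)^{-1/2}\big)\qquad(j\ge0).
$$
For all sufficiently large $j$ we have $\theta^{\beta_j}\equiv1$, and $\nu_j$ decays exponentially in $k_j$. Hence $X_j\le k_j^{-1/4}$ for large $j$. By downward induction this holds for all $j\ge1$, because $Ck_j^{C\eps-1/2}\le k_j^{-1/4}$. The inequality for $j=0$ then gives
\begin{equation}\label{res}
\cR_{1/3}(\mu-\bar\mu)\le C\lambda^{-C\eps}\ell^{1-d}.
\end{equation}

\emph{Step 4: Conclusion.} Let $\beta=\frac13e^{-s}$, $s\ge0$, and write $\omega=\omega^\beta$. At each site we now take an \emph{old} lead, of fixed weight $\eta+\lambda^2\gamma\theta_x$, and a \emph{new} lead, of weight $\omega_x$. The new lead is omitted if $\omega_x=0$. We consider only functions which vanish on the old leads, and denote their values on the new leads by $\varphi_x$. Let $\cR(s)$ be the supremum of $2(\mu,\varphi)-\cE(\varphi)$ over these functions.

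To bound $\cR(0)$, let $\tilde\varphi_x$ be the weighted mean of $\varphi$ over the leads at $x$. By Jensen's inequality, $\cE(\tilde\varphi)\le\cE(\varphi)$. By \eqref{split},
$$
\sum_i\eta_i(\varphi_i-\tilde\varphi_{x(i)})^2\le\sum_i\eta_i(\varphi_i-\bar\varphi_i)^2\le C\cE(\varphi).
$$
Write $(\mu,\varphi)=(\mu,\varphi-\tilde\varphi)+(\bar\mu,\tilde\varphi)+(\mu-\bar\mu,\tilde\varphi)$. We estimate the first two terms by the Cauchy--Schwarz inequality on the new and the old leads, respectively, and by \eqref{contact0}. For the third term we use \eqref{res}. This gives
\begin{equation}\label{R0}
\cR(0)\le C\lambda^{-C\eps}\ell^{1-d}.
\end{equation}

For any $s$, the maximizer satisfies
$$
\varphi_x=\varphi^0_x+\bar\varphi_x,\qquad \varphi^0_x:=\frac{\mu_x}{\omega_x\gamma_x}=\frac{e^s\,1_\Omega(x)}{\lambda^2R^d\,\gamma_x}.
$$
The map $\varphi\mapsto\bar\varphi$ is given by a strictly substochastic matrix, so $\varphi\ge\varphi^0\ge0$. Hence
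\begin{equation}\label{Theta}
\cR(s)=(\mu,\varphi^0)+\Theta(s),\qquad \Theta(s):=(\mu,\bar\varphi)\ge c\,(\mu,S\mu).
\end{equation}
Put $\sigma_x=\sum_yS_{xy}\omega_y\le\gamma_x$ and $\Psi(s)=\sum_x\mu_x\varphi^0_x\sigma_x$. Since $\cE_x(\varphi)=\sum_yS_{xy}\omega_y\varphi_y^2-\gamma_x\bar\varphi_x^2$, we have
$$
\sum_x\omega_x\cE_x(\varphi)=\sum_x\omega_x\big(\sigma_x\varphi_x^2-\gamma_x\bar\varphi_x^2\big)\le C\Psi+2\Theta .
$$
Thus \eqref{dE}, with $r=\omega$ on the new leads and $r=0$ on the old ones, gives
$$
\cR'(s)\le(\mu,\varphi^0)+C\eps(\Psi+\Theta).
$$
By \eqref{derbound}, $|d\gamma_x/ds|\le C\eps\sigma_x$, so that $\frac d{ds}(\mu,\varphi^0)\ge(\mu,\varphi^0)-C\eps\Psi$. Subtracting, we obtain $\Theta'\le C\eps(\Psi+\Theta)$.

On the other hand, $\sum_{x\notin\Omega}\chi_x\le C$ and $S\le C$. Together with \eqref{Theta}, this shows that
$$
\Psi\le C\,\frac{(\mu,S\omega^{1/3})}{\lambda^2R^d}\le C(\mu,S\mu)+CR^{-d}\le C\Theta+CR^{-d}.
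$$
By Gronwall's inequality and \eqref{R0}, both $\Theta(s)$ and $\Psi(s)$ are at most $Ce^{C\eps s}\lambda^{-C\eps}\ell^{1-d}$. Since $\lambda^2R^d\ell^{1-d}=\lambda^{-d\eps}$, it follows that
$$
\sum_y\mu_y\sigma_y\le Ce^{-s}\lambda^2R^d\,\Psi(s)\le C\lambda^{-C\eps}e^{-s/2}.
$$
Finally, for $|y-b|\le\ell$ we have $\theta_y\le e\lambda^\alpha\le\frac12$, and hence $\mu_y\ge cR^{-d}=c\lambda^{d\eps}\ell^{-d}$. This proves Lemma~\ref{escape}, and with it Proposition~\ref{prop} and Theorem~\ref{main}. \qed

\end{document}
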